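\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,esint,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Regularity for orthotropic functionals]{Lipschitz and $C^{1,\alpha}$ regularity for orthotropic functionals with general growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

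\begin{abstract}
We prove that local minimizers of orthotropic functionals with $\phi$-growth have H\"older continuous gradients in every dimension, provided that the lower growth exponent of the N-function $\phi$ is at least $2$, or is slightly below $2$. In particular, orthotropic $p$-harmonic functions are of class $C^{1,\alpha}$ for all $p\ge2$. Continuity of their gradient was previously known only in the plane. We also prove local Lipschitz regularity for the whole range of growth exponents $1<p\le q<\infty$. For bounded minimizers, both results allow a different N-function in each direction, with no condition on the gap between the growth rates. The proofs combine a De Giorgi iteration that uses only half a derivative with a blow-up argument at a suitably chosen extreme value of the gradient.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

This paper concerns the gradient of local minimizers of the orthotropic functional
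\begin{equation}\label{functional}
\mathfrak F(u;\Omega):=\sum_{i=1}^n\int_\Omega\phi_i(|u_{x_i}|)\,dx .
\end{equation}
Here $\Omega\subset\R^n$ is open, $n\ge2$, and $\phi_1,\dots,\phi_n$ are N-functions whose growth lies between two exponents $1<p\le q<\infty$ in the sense of Assumption~\ref{assump:growth}. The principal case is $\phi_1=\dots=\phi_n=\phi$.

\begin{definition}
Let $u\in W^{1,1}_{\loc}(\Omega)$ satisfy $\phi_i(|u_{x_i}|)\in L^1_{\loc}(\Omega)$ for all $i$. We call $u$ a local minimizer of $\mathfrak F$ if
\[
\mathfrak F(u;B)\le\mathfrak F(u+\zeta;B)\quad\text{for all balls }B\Subset\Omega\text{ and all }\zeta\in C^1_0(B).
\]
\end{definition}

We extend each $\phi_i$ to an even function on $\R$. Local minimizers are then weak solutions of
\begin{equation}\label{mainPDE}
\sum_{i=1}^n\big(\phi_i'(u_{x_i})\big)_{x_i}=0\quad\text{in }\Omega .
\end{equation}
For $\phi_i(t)=|t|^p/p$ this is the orthotropic, or pseudo, $p$-Laplace equation.

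For the isotropic integrand $\phi(|\xi|)$, H\"older continuity of the gradient is classical; see Lieberman \cite{Lie91}. That theory rests on the fact that ellipticity is lost only at $\xi=0$. The Hessian of the integrand in \eqref{functional} is
\[
\diag\big(\phi_1''(\xi_1),\dots,\phi_n''(\xi_n)\big),
\]
and it may degenerate or blow up on every coordinate hyperplane. Thus a large gradient does not make \eqref{mainPDE} uniformly elliptic.

Lee, Ok and Stroffolini \cite{LOS26} recently proved that, if $\phi_1=\dots=\phi_n$ and $2\le p\le q$, then local minimizers are locally Lipschitz. Our main theorem shows that the same hypotheses give $C^{1,\alpha}$ regularity, and that the Lipschitz estimate does not require $p\ge2$.

\begin{theorem}\label{thm:main}
Let $\phi_1=\dots=\phi_n=\phi$ satisfy Assumption~\ref{assump:growth} with $1<p\le q<\infty$, and let $u$ be a local minimizer of $\mathfrak F$. For $B_{2r}\Subset\Omega$ set
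\[
M:=\phi^{-1}\bigg(\fint_{B_{2r}}\phi(|\nabla u|)\,dx\bigg).
\]
\begin{itemize}
\item[(i)] The function $u$ is locally Lipschitz, and $\|\nabla u\|_{L^\infty(B_r)}\le c(n,p,q)\,M$.
\item[(ii)] There exist $p_0=p_0(n,q)\in(1,2)$ and $\alpha=\alpha(n,q)\in(0,1)$ with the following property. If $p\ge p_0$, and in particular if $p\ge2$, then $u\in C^{1,\alpha}_{\loc}(\Omega)$ and
\[
|\nabla u(x)-\nabla u(y)|\le c(n,q)\,M\Big(\frac{|x-y|}{r}\Big)^{\alpha}\quad\text{for all }x,y\in B_{r/2}.
\]
\end{itemize}
\end{theorem}

When the $\phi_i$ are different, minimizers can be unbounded \cite{Gia87}. For bounded minimizers we obtain the same regularity as above.

\begin{theorem}\label{thm:aniso}
Let $\phi_1,\dots,\phi_n$ satisfy Assumption~\ref{assump:growth} with $1<p\le q<\infty$, and let $u$ be a locally bounded local minimizer of $\mathfrak F$. Then $u$ is locally Lipschitz, and for $B_{2r}\Subset\Omega$,
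\[
\max_i\|\phi_i(u_{x_i})\|_{L^\infty(B_r)}\le c(n,p,q)\,\max_i\phi_i\Big(\frac1r\osc_{B_{2r}}u\Big).
\]
If $p\ge p_0$, then $u\in C^{1,\alpha}_{\loc}(\Omega)$, where $p_0$ and $\alpha$ are as in Theorem~\ref{thm:main}.
\end{theorem}

The numbers $p_0$ and $\alpha$ come from a compactness argument and are not explicit. For $\phi(t)=|t|^p/p$ with $p>2$, the solution $|x_1|^{p/(p-1)}-|x_2|^{p/(p-1)}$ shows that $\alpha\le1/(p-1)$. We do not settle whether the gradient is continuous everywhere when $1<p<p_0$ and $n\ge3$. In that range we have the following partial result. Here $\nabla u$ is called continuous at $x_0$ if its essential oscillation on $B_\rho(x_0)$ tends to zero with $\rho$.

\begin{theorem}\label{thm:partial}
Let $u$ be as in Theorem~\ref{thm:main} or Theorem~\ref{thm:aniso}, with any $1<p\le q<\infty$. Then $\nabla u$ is continuous at every point where $u$ is differentiable. If $q\le2$, then $\nabla u$ is continuous at every point outside a set of $\mathcal H^{n-2}$-measure zero.
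\end{theorem}

Gradient bounds for orthotropic functionals with power growth originate in the work of Ural'tseva and Urdaletova \cite{UU}. For a single exponent $p\ge2$, Lipschitz regularity was proved by Bousquet, Brasco and Julin \cite{BBJ16} when $n=2$ or $p\ge4$, and by Bousquet, Brasco, Leone and Verde \cite{BBLV18} in general. Demengel \cite{Dem16} gave a viscosity approach, and the case $1<p<2$ follows from a theorem of Fonseca and Fusco \cite{FF97}. For $\phi_i(t)=|t|^{p_i}/p_i$, bounded minimizers are known to be Lipschitz if all $p_i\ge2$ \cite{BB20} or if all $p_i\le2$ \cite{BBL24}. A statement for all exponents appears in \cite{Lie05}, but a gap in its proof is reported in \cite[Remark~1.4]{BB20}. Theorem~\ref{thm:aniso} includes the mixed case $\min p_i<2<\max p_i$.

Continuity of the gradient has so far been obtained only in the plane. There, Bousquet and Brasco \cite{BB18} proved that orthotropic $p$-harmonic functions are $C^1$; see also De Silva and Savin \cite{DSS10}, and Lindqvist and Ricciotti \cite{LR18}. Very recently, still in the plane, Miao and Xiao \cite{MX26} proved $C^{1,\alpha}$ regularity for $1<p<\infty$, and Katgi \cite{Kat26} obtained the optimal exponent $1/(p-1)$ for $p>2$. For $n\ge3$, $C^1$ regularity is recorded as an open problem in \cite[Section~1.3]{BBL24}, even for a single power. Theorem~\ref{thm:main} answers this question for every power $p\ge p_0(n,2)$.

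Our proofs rest on two observations. The first is the identity $\nabla(u_{x_j})=(\nabla u)_{x_j}$. Because of it, control of $u_{x_j}$ in the single direction $x_j$, together with a bound on $\nabla u$, yields half a derivative in all directions. This is enough for a De Giorgi iteration, and it needs no ellipticity in the other directions. It gives the Lipschitz estimates. It also shows that a solution close to an affine function has an almost constant gradient.

The second observation is a choice of extreme point. Consider an entire Lipschitz solution $u$, and let $\xi^0\neq0$ maximize
\[
\tfrac12|\xi|^2+|\xi_1|+\dots+|\xi_n|
\]
over the closure of the range of $\nabla u$. This convex function has corners exactly where the equation degenerates. Consequently, for a suitable vector $d$, the function $w=d\cdot(\xi^0-\nabla u)$ satisfies
\[
w\ge\tfrac12|\nabla u-\xi^0|^2+\sum_{j:\ \xi^0_j=0}|u_{x_j}| .
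\]
The degenerate components of the gradient are thus bounded by $w$, rather than by $\sqrt w$. This makes the De Giorgi iteration for $w$ uniform at arbitrarily small levels. We deduce that a rescaled limit of $u$ has extremal slope along a whole line, and hence is affine.

Several other ingredients are borrowed. The regularization of $\phi_i$ is that of \cite{LOS26}. In the Caccioppoli inequalities we integrate by parts to replace the Hessian of the integrand by its gradient; this device is attributed to Naumann in \cite{BBL24}, where it is also used. Lemma~\ref{lem:cacc1} is a level-set form of the standard integral identity for the stress field; see for instance \cite{GM23}. Arguments at extreme points of the range of the gradient appear in \cite{DSS10,CF14,Moo20}. The rigidity of a Lipschitz function with a line of maximal slope is due to Crandall and Evans \cite{CE01}. The final iteration uses shifted N-functions in the spirit of \cite{DE08}. In the plane, intrinsic rescaling and compactness are also used in \cite{MX26}.

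Section~\ref{sect:preliminaries} contains the growth assumption and the De Giorgi-type lemma. Section~\ref{sect:reg} reduces the problem to smooth solutions. In Section~\ref{sect:cacc} we prove two Caccioppoli inequalities and a flatness lemma. Section~\ref{sect:proof} contains the uniform estimates and the proofs of the theorems.

\section{Preliminaries and notation}\label{sect:preliminaries}

We write $B_r(x)$ for the open ball, and omit the center when it is the origin or is clear from the context. For $d\in\R^n$ we put $\partial_d:=d\cdot\nabla$. For $I\subset\{1,\dots,n\}$, $\nabla_Iw$ is the vector whose $i$-th component is $w_{x_i}$ if $i\in I$ and $0$ otherwise. The norm of $L^2(\R^n)$ is $\|\cdot\|_2$. The constant $c$ may change from line to line.

\subsection{Orlicz functions}
We use the same growth condition as \cite{LOS26}.

\begin{assumption}\label{assump:growth}
The function $\phi\in C^1([0,\infty))$ satisfies $\phi(0)=0$, $\phi'>0$ on $(0,\infty)$, and, for some $1<p\le q<\infty$,
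\[
\lambda^{p-1}\phi'(t)\le\phi'(\lambda t)\le\lambda^{q-1}\phi'(t)\quad\text{for all }t>0,\ \lambda\ge1 .
\]
In this case we write $\phi\in\cN(p,q)$.
\end{assumption}

The class $\cN(p,q)$ grows when $p$ decreases or $q$ increases. We therefore assume from now on that
\[
1<p\le2\le q .
\]
Every $\phi\in\cN(p,q)$ is strictly convex, and for $t>0$ and $\lambda\ge1$,
\begin{equation}\label{growth1}
\lambda^p\phi(t)\le\phi(\lambda t)\le\lambda^q\phi(t),\qquad p\,\phi(t)\le t\phi'(t)\le q\,\phi(t).
\end{equation}
We denote by $\phi^{-1}$ the inverse of $\phi$ on $[0,\infty)$. If $\phi\in C^2((0,\infty))$, the growth condition is equivalent to
\begin{equation}\label{growth2}
p-1\le\frac{t\phi''(t)}{\phi'(t)}\le q-1\quad\text{for all }t>0 .
\end{equation}
We call $\phi$ \emph{regular} if its even extension belongs to $C^\infty(\R)$ and $\phi''>0$ on $\R$.

By \eqref{growth1}, $\phi$ satisfies the $\Delta_2$-condition. Hence mollifications converge in the Orlicz space $L^\phi$, and $f\mapsto\int\phi(f)\,dx$ is continuous on $L^\phi$. The conjugate function $\phi^*$ satisfies $\phi^*(\phi'(t))=t\phi'(t)-\phi(t)\le(q-1)\phi(t)$. Thus $f\in L^\phi$ implies $\phi'(f)\in L^{\phi^*}$.

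\subsection{A De Giorgi-type lemma}
The next inequality takes the place of the Sobolev inequality.

\begin{lemma}\label{lem:half}
Let $e$ be a unit vector. Suppose that $f\in C_0^\infty(\R^n)$ and $g,h\in C^\infty_0(\R^n;\R^n)$ satisfy $\nabla f=\partial_eg+h$. Then
\[
\|f\|_2^2\le c(n)\,|\{f\ne0\}|^{\frac1n}\big(\|g\|_2\|\partial_ef\|_2+\|h\|_2\|f\|_2\big).
\]
\end{lemma}

\begin{proof}
Assume $f\not\equiv0$. Taking the unitary Fourier transform, we get $|\zeta||\hat f|\le|\zeta\cdot e||\hat g|+|\hat h|$. We multiply by $|\hat f|$, integrate, and use the Cauchy--Schwarz inequality and Plancherel's theorem:
\[
\int_{\R^n}|\zeta||\hat f(\zeta)|^2\,d\zeta\le\|g\|_2\|\partial_ef\|_2+\|h\|_2\|f\|_2 .
\]
On the other hand, $|\hat f|^2\le|\{f\neq0\}|\,\|f\|_2^2$ pointwise. Choose $R$ with $|B_R|\,|\{f\ne0\}|=\frac12$. Then $\int_{B_R}|\hat f|^2\,d\zeta\le\frac12\|f\|_2^2$, so the left-hand side above is at least $\frac R2\|f\|_2^2$.
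\end{proof}

\begin{lemma}\label{lem:DG}
For every $\Lambda\ge1$ there exists $\nu=\nu(n,\Lambda)>0$ with the following property. Let $e$ be a unit vector, and let $W\in C^\infty(B_1)$ and $g,h\in C^\infty(B_1;\R^n)$ satisfy
\[
\nabla W=\partial_eg+h\ \text{ in }B_1,\qquad|g|\le\Lambda\ \text{ on }\{0<W<1\}.
\]
Suppose that for all $0\le t<1$ and $\frac12\le\rho<r\le\frac34$,
\begin{equation}\label{DGclass}
\int_{B_\rho\cap\{t<W<1\}}\big(|\partial_eW|^2+|h|^2\big)\,dx\le\frac{\Lambda}{(r-\rho)^2}\,|B_r\cap\{W>t\}| .
\end{equation}
If $|B_{3/4}\cap\{W>0\}|\le\nu$, then $W\le1$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
For $m\ge0$ set
\[
t_m:=1-2^{-m},\quad r_m:=\tfrac12+2^{-m-2},\quad\rho_m:=\tfrac12(r_m+r_{m+1}),\quad Y_m:=|B_{r_m}\cap\{W>t_m\}|.
\]
Take $\eta\in C_0^\infty(B_{\rho_m};[0,1])$ with $\eta=1$ on $B_{r_{m+1}}$ and $|\nabla\eta|\le c2^m$. Take $\chi\in C^\infty(\R;[0,1])$ with $\chi=0$ on $(-\infty,t_m]$, $\chi=1$ on $[t_{m+1},\infty)$, $|\chi'|\le c2^m$ and $|\chi''|\le c4^m$. The function $f:=\eta\chi(W)$ satisfies $\nabla f=\partial_e\tilde g+\tilde h$, where
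\begin{align*}
\tilde g&:=\eta\chi'(W)g,\\
\tilde h&:=\chi(W)\nabla\eta+\eta\chi'(W)h-\big(\chi'(W)\partial_e\eta+\eta\chi''(W)\partial_eW\big)g .
\end{align*}
Both $\chi'(W)$ and $\chi''(W)$ vanish outside $\{t_m<W<1\}$. Hence \eqref{DGclass}, with level $t_m$ and radii $\rho_m<r_m$, gives
\[
\|f\|_2\le Y_m^{1/2},\quad\|\tilde g\|_2\le c2^mY_m^{1/2},\quad\|\partial_ef\|_2\le c4^mY_m^{1/2},\quad\|\tilde h\|_2\le c8^mY_m^{1/2},
\]
with $c=c(n,\Lambda)$. Since $|\{f\ne0\}|\le Y_m$, Lemma~\ref{lem:half} yields
\[
Y_{m+1}\le\|f\|_2^2\le c\,8^m\,Y_m^{1+\frac1n}.
\]
If $cY_0^{1/n}\le8^{-n}$, then $Y_m\le8^{-nm}Y_0$ by induction. Thus $|B_{1/2}\cap\{W\ge1\}|=0$, and the claim follows from the continuity of $W$.
\end{proof}

\section{Regularization}\label{sect:reg}

We recall the construction in \cite[Section~3]{LOS26}. Let $\phi\in\cN(p,q)$ and $0<\epsilon<1$, and let $\varrho_\epsilon\in C_0^\infty((0,\epsilon))$ be nonnegative with integral one. Define $\tilde\phi_\epsilon$ and $\psi_\epsilon$ by $\tilde\phi_\epsilon(0)=0$ and
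\[
\tilde\phi_\epsilon'(t):=\int_0^\infty\phi'(st)\varrho_\epsilon(s-1)\,ds,\qquad
\psi_\epsilon(t):=\tilde\phi_\epsilon\big(\sqrt{\epsilon^2+t^2}\big)-\tilde\phi_\epsilon(\epsilon).
\]
Then $\tilde\phi_\epsilon\in\cN(p,q)\cap C^\infty((0,\infty))$, and $\phi'\le\tilde\phi'_\epsilon\le(1+\epsilon)^{q-1}\phi'$ on $[0,\infty)$. For $t\ne0$ and $s=\sqrt{\epsilon^2+t^2}$ we have
\[
\frac{t\psi_\epsilon''(t)}{\psi_\epsilon'(t)}=\frac{\epsilon^2}{s^2}+\frac{t^2}{s^2}\,\frac{s\tilde\phi_\epsilon''(s)}{\tilde\phi_\epsilon'(s)}\in[p-1,q-1],
\]
because $p\le2\le q$. Also $\psi_\epsilon''(0)=\tilde\phi_\epsilon'(\epsilon)/\epsilon>0$. So $\psi_\epsilon$ is a regular element of $\cN(p,q)$. Moreover,
\begin{equation}\label{psiphi}
\phi(t)-2^{q-1}\phi(\epsilon)\le\psi_\epsilon(t)\le(1+\epsilon)^{q-1}\phi(\epsilon+|t|)\quad\text{for all }t\in\R .
\end{equation}
In particular, $\psi_\epsilon\to\phi$ and $\psi_\epsilon^{-1}\to\phi^{-1}$ locally uniformly as $\epsilon\to0$. We write $\psi_{i,\epsilon}$ for the function obtained from $\phi_i$.

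Let $u$ be a local minimizer of $\mathfrak F$, let $B_{2r}\Subset\Omega$, and put $B:=B_{3r/2}$. For $\epsilon<\min\{1,r/2\}$, let $U^\epsilon\in C^\infty(\overline B)$ be the standard mollification of $u$ at scale $\epsilon$. Smooth boundary data on a ball satisfy the bounded slope condition. By the Hilbert--Haar theory \cite[Chapter~1]{Giu03}, the functional
\[
\mathfrak F_\epsilon(v):=\sum_{i=1}^n\int_B\psi_{i,\epsilon}(v_{x_i})\,dx
\]
therefore has a minimizer $u^\epsilon$ among the Lipschitz functions equal to $U^\epsilon$ on $\partial B$. Its Euler--Lagrange equation
\begin{equation}\label{regPDE}
\sum_{i=1}^n\big(\psi_{i,\epsilon}'(u^\epsilon_{x_i})\big)_{x_i}=0\quad\text{in }B
\end{equation}
is uniformly elliptic on the bounded range of $\nabla u^\epsilon$. Hence $u^\epsilon\in C^\infty(B)$ by the De Giorgi--Nash and Schauder theories. By the maximum principle,
\begin{equation}\label{maxpr}
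\osc_Bu^\epsilon\le\osc_{B_{2r}}u .
\end{equation}

\begin{proposition}[Convergence]\label{prop:conv}
As $\epsilon\to0$, we have $\limsup\mathfrak F_\epsilon(u^\epsilon)\le\mathfrak F(u;B)$ and $u^\epsilon\to u$ in $W^{1,1}(B)$.
\end{proposition}

\begin{proof}
We have $\mathfrak F_\epsilon(u^\epsilon)\le\mathfrak F_\epsilon(U^\epsilon)$, and $U^\epsilon_{x_i}\to u_{x_i}$ in $L^{\phi_i}(B)$. So the first assertion follows from the upper bound in \eqref{psiphi}. The lower bound then gives $\limsup\mathfrak F(u^\epsilon;B)\le\mathfrak F(u;B)$.

The function $u^\epsilon-U^\epsilon$ is Lipschitz and vanishes on $\partial B$. Its gradient is thus a bounded a.e.\ limit of gradients of $C^1_0(B)$ functions, and it is an admissible test function in \eqref{mainPDE}. Therefore
\begin{multline*}
\sum_{i=1}^n\int_B\Big[\phi_i(u^\epsilon_{x_i})-\phi_i(u_{x_i})-\phi_i'(u_{x_i})(u^\epsilon_{x_i}-u_{x_i})\Big]dx\\
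=\mathfrak F(u^\epsilon;B)-\mathfrak F(u;B)-\sum_{i=1}^n\int_B\phi_i'(u_{x_i})(U^\epsilon_{x_i}-u_{x_i})\,dx .
\end{multline*}
The last sum tends to zero by H\"older's inequality in Orlicz spaces. Hence the nonnegative integrands on the left tend to zero in $L^1(B)$. By strict convexity, $\nabla u^\epsilon\to\nabla u$ in measure. By \eqref{growth1} the gradients are bounded in $L^p(B)$, so they converge in $L^1(B)$. Poincar\'e's inequality for $u^\epsilon-U^\epsilon$ completes the proof.
\end{proof}

\section{Caccioppoli-type inequalities}\label{sect:cacc}

Rescaling \eqref{regPDE} leads to the following setting. Let $R\ge1$, let $b_i\in C^\infty(\R)$ with $b_i'>0$, and let $v\in C^\infty(B_R)$ satisfy
\begin{equation}\label{bPDE}
\sum_{i=1}^n\big(b_i(v_{x_i})\big)_{x_i}=0\quad\text{and}\quad\max_i|v_{x_i}|\le1\quad\text{in }B_R .
\end{equation}
Note that $-v$ satisfies \eqref{bPDE} with $-b_i(-t)$ in place of $b_i(t)$. Put $\sigma_i:=b_i(v_{x_i})$ and $a_i:=b_i'(v_{x_i})$. For every $d\in\R^n$ and every Lipschitz function $\zeta$ with compact support in $B_R$,
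\begin{equation}\label{diffeq}
\int\partial_d\sigma\cdot\nabla\zeta\,dx=0,\qquad\text{where}\quad\partial_d\sigma_i=a_i(\partial_dv)_{x_i}.
\end{equation}
Given $0<\rho<r\le R$, we let $\eta\in C_0^\infty(B_r;[0,1])$ satisfy $\eta=1$ on $B_\rho$ and $|\nabla\eta|^2+|D^2\eta|\le c(r-\rho)^{-2}$.

The first inequality involves no ellipticity constants.

\begin{lemma}\label{lem:cacc1}
Suppose that $|b_i|\le\Lambda$ on $[-1,1]$ for all $i$. Then for every $j$, every $t\in[-1,1]$ and $0<\rho<r\le R$,
\[
\sum_{i=1}^n\int_{B_\rho\cap\{v_{x_j}>t\}}a_ia_jv_{x_ix_j}^2\,dx\le\frac{c(n)\Lambda^2}{(r-\rho)^2}\,|B_r\cap\{v_{x_j}>t\}| .
\]
\end{lemma}

\begin{proof}
Let $z:=(\sigma_j-b_j(t))_+$. Then $0\le z\le2\Lambda$ and $\{z>0\}=\{v_{x_j}>t\}$. We use \eqref{diffeq} with $d=e_j$ and $\zeta=z\eta^2$, and then integrate by parts in $x_j$:
\begin{align*}
\sum_{i=1}^n\int_{\{z>0\}}a_ia_jv_{x_ix_j}^2\eta^2\,dx&=-\int z\,\sigma_{x_j}\cdot\nabla(\eta^2)\,dx\\
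&=\int z_{x_j}\,\sigma\cdot\nabla(\eta^2)\,dx+\int z\,\sigma\cdot\nabla(\eta^2)_{x_j}\,dx\\
&\le\frac12\int z_{x_j}^2\eta^2\,dx+\frac{c\Lambda^2}{(r-\rho)^2}|B_r\cap\{z>0\}| .
\end{align*}
The integral $\int z_{x_j}^2\eta^2\,dx$ is the term $i=j$ on the left, so it can be absorbed.
\end{proof}

\begin{lemma}[Flatness]\label{lem:flat}
Suppose that $|b_i|\le\Lambda$ on $[-1,1]$ for all $i$. Fix $j$, and suppose that $b_j'\ge1/\Lambda$ on an interval $[s,s+2\kappa]\subset[-1,1]$ with $\kappa>0$. There exists $\omega=\omega(n,\Lambda,\kappa)>0$ such that $v_{x_j}\le s+2\kappa$ in $B_{1/2}$ whenever one of the following holds:
\begin{itemize}
\item[(a)] $|B_{3/4}\cap\{v_{x_j}>s+\kappa\}|\le\omega$;
\item[(b)] $\|v-\ell\|_{L^2(B_1)}\le\omega$ for an affine function $\ell$ with $\ell_{x_j}\le s$.
\end{itemize}
\end{lemma}

\begin{proof}
For $s\le t<s+2\kappa$, Lemma~\ref{lem:cacc1} gives
\begin{equation}\label{vjj}
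\int_{B_\rho\cap\{t<v_{x_j}<s+2\kappa\}}v_{x_jx_j}^2\,dx\le\frac{c\Lambda^4}{(r-\rho)^2}\,|B_r\cap\{v_{x_j}>t\}| .
\end{equation}
Case (a) now follows from Lemma~\ref{lem:DG} with
\[
W=\frac{v_{x_j}-s-\kappa}{\kappa},\qquad e=e_j,\qquad g=\frac{\nabla v}{\kappa},\qquad h=0 .
\]

For (b), let $f:=\eta\min\{(v_{x_j}-s)_+,\kappa\}$, where $\eta$ is the cut-off function for the radii $\frac34<\frac78$. By \eqref{vjj} with $t=s$, $\rho=\frac78$ and $r=1$, we have $\|f_{x_j}\|_2\le c(n,\Lambda)$. Since $f(v-\ell)_{x_j}\ge0$ everywhere,
\[
\kappa^2|B_{3/4}\cap\{v_{x_j}>s+\kappa\}|\le\int f\,(v-\ell)_{x_j}\,dx=-\int f_{x_j}(v-\ell)\,dx\le c\,\|v-\ell\|_{L^2(B_1)} .
\]
After decreasing $\omega$, the conclusion follows from the first case.
\end{proof}

\begin{corollary}\label{cor:flat}
Let $v^k$ satisfy \eqref{bPDE} in $B_1$ with functions $b_i^k$ that are uniformly bounded on $[-1,1]$. Suppose there are numbers $\tau_i$ such that $\liminf_{k}\min_{K}(b_i^k)'>0$ for all $i$ and all compact sets $K\subset[-1,1]\setminus\{\tau_i\}$. If $v^k\to\xi\cdot x$ uniformly in $B_1$, then $\nabla v^k\to\xi$ uniformly in $B_{1/2}$.
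\end{corollary}

\begin{proof}
Fix $j$ and $\delta>0$, and note that $|\xi_j|\le1$. We claim that $v^k_{x_j}\le\xi_j+\delta$ in $B_{1/2}$ for large $k$. This is trivial if $\xi_j+\delta\ge1$. Otherwise, apply Lemma~\ref{lem:flat}(b) with an interval $[s,s+2\kappa]\subset[\xi_j,\xi_j+\delta]\setminus\{\tau_j\}$. The lower bound follows by considering $-v^k$.
\end{proof}

The second inequality is homogeneous in the level $t$. This is what the blow-up argument will need.

\begin{lemma}\label{lem:cacc2}
Let $\{1,\dots,n\}$ be the disjoint union of $I$ and $J$. Let $d\in\R^n$ satisfy $|d|\le\Lambda$ and $d_j=0$ for $j\in J$. Let $\beta$ be a constant such that $w:=\beta-\partial_dv\ge0$. Suppose there are constants $\gamma_j$ and $\delta_0>0$ such that, on $\{w<\delta_0\}$,
\begin{equation}\label{structure}
\Lambda^{-1}\le a_i\le\Lambda\quad\text{for }i\in I,\qquad|\sigma_j-\gamma_j|\le\Lambda w\quad\text{for }j\in J .
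\end{equation}
Then for $0<t\le\delta_0$ and $0<\rho<r\le R$,
\begin{equation}\label{cacc2}
\int_{B_\rho\cap\{w<t\}}|\nabla_Iw|^2\,dx\le\frac{c(n,\Lambda)\,t^2}{(r-\rho)^2}\,|B_r\cap\{w<t\}| .
\end{equation}
\end{lemma}

\begin{proof}
Let $z:=(t-w)_+$. Then $0\le z\le t$, and $\partial_d\sigma_i=a_iz_{x_i}$ on $\{z>0\}$. We take $\zeta=z\eta^2$ in \eqref{diffeq}. In the terms containing $(\eta^2)_{x_j}$ with $j\in J$, we integrate by parts in the direction $d$. This gives
\[
\sum_{i=1}^n\int a_iz_{x_i}^2\eta^2\,dx=-\sum_{i\in I}\int a_i\,z\,z_{x_i}(\eta^2)_{x_i}\,dx+\sum_{j\in J}\int(\sigma_j-\gamma_j)\,\partial_d\big(z(\eta^2)_{x_j}\big)\,dx .
\]
We drop the nonnegative terms with $i\in J$ on the left. Since $|\partial_dz|\le\Lambda|\nabla_Iz|$, it follows from \eqref{structure} that
\[
\int|\nabla_Iz|^2\eta^2\,dx\le c\,t\int_{\{z>0\}}|\nabla_Iz|\,\eta|\nabla\eta|\,dx+c\,t^2\int_{\{z>0\}}|D^2(\eta^2)|\,dx .
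\]
Young's inequality gives \eqref{cacc2}.
\end{proof}

\section{Proof of the main theorems}\label{sect:proof}

We first prove estimates for a solution $u\in C^\infty(B_r(x_0))$ of
\begin{equation}\label{smoothPDE}
\sum_{i=1}^n\big(\psi_i'(u_{x_i})\big)_{x_i}=0,\qquad\text{with regular }\psi_1,\dots,\psi_n\in\cN(p,q).
\end{equation}
They will be applied to $u^\epsilon$. We write $E:=\max_i\psi_i(u_{x_i})$.

\begin{proposition}[Uniform Lipschitz estimate]\label{prop:Lip}
There is $c=c(n,p,q)$ such that
\begin{equation}\label{Lip-osc}
E(x_0)\le c\,\max_i\psi_i\Big(\frac1r\osc_{B_r(x_0)}u\Big).
\end{equation}
If $\psi_1=\dots=\psi_n$, then also
\begin{equation}\label{Lip-energy}
E(x_0)\le c\fint_{B_r(x_0)}E\,dx .
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1 (improvement on an ellipsoid).}
For $\lambda,L>0$ set
\[
m_i:=\psi_i^{-1}(\lambda),\qquad T:=\diag(L/m_1,\dots,L/m_n),\qquad\mathcal E=\mathcal E(x,\lambda,L):=x+TB_1 .
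\]
We claim that there is $\omega_1=\omega_1(n,p,q)\in(0,1)$ with the following property. If $\mathcal E\subset B_r(x_0)$, if $E\le\lambda$ on $\mathcal E$, and if
\begin{equation}\label{small}
\osc_{\mathcal E}u\le\omega_1L\qquad\text{or}\qquad\fint_{\mathcal E}E\,dy\le\omega_1\lambda,
\end{equation}
then $E(x)\le\lambda/2$.

Indeed, $v(y):=(u(x+Ty)-u(x))/L$ satisfies \eqref{bPDE} in $B_1$ with the odd functions $b_i(t)=m_i\psi_i'(m_it)/\lambda$. By \eqref{growth1}, $p\le b_i(1)\le q$. Hence $|b_i|\le q$ on $[-1,1]$. By \eqref{growth2} and Assumption~\ref{assump:growth}, $b_i'(t)\ge(p-1)t^{q-2}$ for $0<t\le1$.

In the first case of \eqref{small} we have $|v|\le\omega_1$. In the second case, $|v_{y_j}|>\frac14$ implies $E\ge4^{-q}\lambda$ at the corresponding point, and so $|\{|v_{y_j}|>\frac14\}|\le4^q\omega_1|B_1|$. For small $\omega_1$ we may thus apply Lemma~\ref{lem:flat} to $\pm v$, with $s=\frac14$ and $\kappa=\frac18$. We obtain $|v_{y_j}(0)|\le\frac12$ for all $j$. By convexity, $E(x)\le\lambda/2$.

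{\bf Step 2 (iteration).}
We may assume that the right-hand side of the estimate to be proved is positive and finite. Put $N:=2\sum_{l\ge0}2^{-l/(n+q)}$ and $\lambda_l:=2^l\lambda_0$.

For \eqref{Lip-osc} we choose
\[
L_l:=L:=\frac1{\omega_1}\osc_{B_r(x_0)}u,\qquad\lambda_0:=\max_i\psi_i(NL/r).
\]
By \eqref{growth1}, the semi-axes of $\mathcal E(x,\lambda_l,L_l)$ are at most $2^{-l/q}r/N$. For \eqref{Lip-energy} we choose $\lambda_0:=N^n\omega_1^{-1}\fint_{B_r(x_0)}E\,dx$, and we take $L_l$ such that $\mathcal E(x,\lambda_l,L_l)$ is a ball of radius $2^{-l/n}r/N$.

In both cases the largest semi-axes sum over $l$ to at most $r/2$. Moreover, \eqref{small} holds for $\mathcal E(x,\lambda_l,L_l)$ whenever this set lies in $B_r(x_0)$. Suppose that $E(x_0)>\lambda_0/2$. Then Step~1 produces inductively points $x_{l+1}\in\mathcal E(x_l,\lambda_l,L_l)$ with
\[
E(x_{l+1})>\lambda_l=\lambda_{l+1}/2 .
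\]
All these ellipsoids lie in $\overline{B_{r/2}(x_0)}$, where $E$ is bounded. This is a contradiction. Hence $E(x_0)\le\lambda_0/2$, which proves both estimates.
\end{proof}

The next proposition is the core of the $C^{1,\alpha}$ estimate.

\begin{proposition}[Decay of oscillation]\label{prop:decay}
For $n\ge2$ and $q\ge2$ there exist $p_0\in[\frac32,2)$ and $\theta\in(0,1)$, depending only on $n$ and $q$, with the following property. Let $v$ satisfy \eqref{bPDE} in $B_1$. Suppose that for each $i$ we have $b_i(0)=0$ and, for some $\tau_i\in[-1,1]$,
\begin{equation}\label{classb}
2^{-q}|t-\tau_i|^{q-2}\le b_i'(t)\le2^q|t-\tau_i|^{p_0-2}\quad\text{for }t\in[-1,1]\setminus\{\tau_i\}.
\end{equation}
Then $\osc_{B_\theta}v_{x_i}\le\frac12$ for all $i$.
\end{proposition}

\begin{proof}
Suppose not. Then for each $k\ge2$ there is a counterexample $v^k$, $b_i^k$, $\tau^k_i$ with $p_0=2-\frac1k$ and $\theta=k^{-k}$. By \eqref{classb}, $|b_i^k|\le2^{q+3}$ on $[-1,1]$. We pass to subsequences without relabeling, and we may assume that $\tau^k\to\tau$.

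{\bf Step 1 (choice of an extreme point).}
Define
\[
G(\xi):=\frac12|\xi-\tau|^2+\sum_{i=1}^n|\xi_i-\tau_i| .
\]
Since $0\le G(\nabla v^k)\le4n$, there is $l=l(k)\in\{0,\dots,k-1\}$ such that the suprema of $G(\nabla v^k)$ over $B_{k^{-l}}$ and over $B_{k^{-l-1}}$ differ by at most $4n/k$. Put $r_k:=k^{-l-1/2}$, and replace $v^k(x)$ by $(v^k(r_kx)-v^k(0))/r_k$. The new function satisfies \eqref{bPDE} in $B_{\sqrt k}$ with the same $b^k_i$. It also satisfies
\begin{equation}\label{blowup}
\sup_{B_{\sqrt k}}G(\nabla v^k)\le\sup_{B_{1/\sqrt k}}G(\nabla v^k)+\frac{4n}k,\qquad\max_i\osc_{B_{1/\sqrt k}}v^k_{x_i}>\frac12 .
\end{equation}
Let $x^k$ be a maximum point of $G(\nabla v^k)$ in $\overline{B_{1/\sqrt k}}$. We may assume that $\nabla v^k(x^k)\to\xi^0$, and that $v^k\to v^\infty$ locally uniformly in $\R^n$. Then
\begin{equation}\label{Gmax}
\sup_{B_{\sqrt k}}G(\nabla v^k)\le G(\xi^0)+o(1).
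\end{equation}
If $\xi^0=\tau$, then $\nabla v^k\to\tau$ uniformly, which contradicts \eqref{blowup}. So the set $I:=\{i:\xi_i^0\ne\tau_i\}$ is nonempty. Let $J$ be its complement, and define
\[
d_i:=\xi_i^0-\tau_i+\operatorname{sgn}(\xi_i^0-\tau_i)\ \ (i\in I),\qquad d_j:=0\ \ (j\in J),\qquad e:=\frac d{|d|}.
\]
Note that $1\le|d|\le3\sqrt n$. We expand the square in $G$, and use the convexity of $|\xi_i-\tau_i|$ for $i\in I$. This gives, for all $\xi\in\R^n$,
\[
G(\xi)\ge G(\xi^0)+d\cdot(\xi-\xi^0)+\frac12|\xi-\xi^0|^2+\sum_{j\in J}|\xi_j-\tau_j| .
\]
By \eqref{Gmax} and $\tau^k\to\tau$, there are therefore numbers $\epsilon_k\to0^+$ such that, in $B_{\sqrt k}$,
\begin{equation}\label{corner}
w^k:=\epsilon_k+d\cdot(\xi^0-\nabla v^k)\ \ge\ \frac12|\nabla v^k-\xi^0|^2+\sum_{j\in J}|v^k_{x_j}-\tau_j^k|+\frac1k .
\end{equation}
Moreover, $w^k(x^k)\to0$.

We now check \eqref{structure} for $w^k$. Let $\mu:=\min_{i\in I}|\xi_i^0-\tau_i|$ and $\delta_0:=\mu^2/32$. On $\{w^k<\delta_0\}$ we have $|\nabla v^k-\xi^0|<\mu/4$. For large $k$ it follows that $\mu/2\le|v^k_{x_i}-\tau^k_i|\le2$ on this set, for all $i\in I$. So \eqref{classb} gives the first part of \eqref{structure}. For $j\in J$, we use \eqref{classb}, Young's inequality and \eqref{corner}:
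\[
|b_j^k(v^k_{x_j})-b_j^k(\tau_j^k)|\le2^{q+1}|v^k_{x_j}-\tau^k_j|^{1-\frac1k}\le2^{q+1}\Big(|v^k_{x_j}-\tau^k_j|+\frac1k\Big)\le2^{q+1}w^k .
\]
Thus, for large $k$, the function $w^k$ satisfies \eqref{cacc2} in $B_{\sqrt k}$ for all $0<t\le\delta_0$, with a constant independent of $k$ and $t$.

{\bf Step 2 (a density bound at all levels).}
We claim that there is $\nu>0$ such that, for every $\delta\in(0,\delta_0]$,
\begin{equation}\label{density}
|B_1\cap\{w^k<\delta\}|>\nu\quad\text{for all sufficiently large }k .
\end{equation}
The important point is that $\nu$ does not depend on $\delta$. Set
\[
W:=2-\frac{2w^k}{\delta},\qquad h:=\nabla_IW,\qquad g:=\frac{2|d|}{\delta}\sum_{j\in J}(v^k_{x_j}-\tau_j^k)\,e_j .
\]
For $j\in J$ we have $W_{x_j}=\frac2\delta\partial_dv^k_{x_j}=\partial_eg_j$. Hence $\nabla W=\partial_eg+h$. By \eqref{corner}, $|g|\le2|d|$ on $\{W>0\}=\{w^k<\delta\}$. Also $|\partial_eW|\le|h|$, because $d_j=0$ for $j\in J$. For $0\le t<1$, inequality \eqref{cacc2} at the level $(1-\frac t2)\delta$ therefore gives \eqref{DGclass}, with a constant independent of $k$ and $\delta$.

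Let $\nu$ be the corresponding number in Lemma~\ref{lem:DG}. For large $k$ we have $x^k\in B_{1/2}$ and $W(x^k)>1$. So the smallness condition of that lemma must fail, and \eqref{density} follows.

{\bf Step 3 (a line of extremal slope).}
Fix $R\ge1$ and $\delta\in(0,\delta_0]$. For $z\in e^\perp\cap B_1$ put
\[
S_z:=\{z+se:|s|\le R\}\subset B_{2R}.
\]
We claim that for all large $k$ there is such a segment on which $w^k<\delta$.

Let $m$ be a positive integer, to be chosen below. We apply \eqref{cacc2} with radii $2R<3R$ at the levels $2^{-l}\delta$, $l=0,\dots,m-1$, and sum. For $\sqrt k\ge3R$ this gives
\begin{equation}\label{logest}
\int_{B_{2R}\cap\{2^{-m}\delta\le w^k<\delta\}}|\partial_e\log w^k|^2\,dx\le c\,mR^{n-2},
\end{equation}
where $c$ is independent of $k$ and $m$. Let $Z$ be the orthogonal projection of $B_1\cap\{w^k<2^{-m}\delta\}$ onto $e^\perp$. By \eqref{density}, $\mathcal H^{n-1}(Z)\ge\nu/2$ for large $k$.

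Suppose that every segment $S_z$ with $z\in Z$ contains a point where $w^k\ge\delta$. Then $w^k$ crosses the whole interval $[2^{-m}\delta,\delta]$ on each of these segments. By the Cauchy--Schwarz inequality,
\[
(m\log2)^2\le2R\int_{S_z\cap\{2^{-m}\delta\le w^k<\delta\}}|\partial_e\log w^k|^2\,d\mathcal H^1\quad\text{for all }z\in Z.
\]
Integrating over $Z$ and using \eqref{logest}, we find $\nu m^2\le c\,mR^{n-1}$. This is false if $m$ was chosen large enough, and the claim follows.

On the segment just found, $|\partial_ev^k-\xi^0\cdot e|=|\epsilon_k-w^k|/|d|\le\delta+\epsilon_k$. Letting $k\to\infty$, we obtain a point $z\in\overline{B_1}$ such that
\[
|v^\infty(z+se)-v^\infty(z)-s\,\xi^0\cdot e|\le\delta|s|\quad\text{for }|s|\le R .
\]
Now let $R\to\infty$ and $\delta\to0$. By compactness there is $z\in\overline{B_1}$ with
\begin{equation}\label{line}
v^\infty(z+se)=v^\infty(z)+s\,\xi^0\cdot e\quad\text{for all }s\in\R .
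\end{equation}

{\bf Step 4 (the limit is affine).}
By \eqref{corner},
\[
|\nabla v^k-\xi^0+d|^2=|\nabla v^k-\xi^0|^2+2(\epsilon_k-w^k)+|d|^2\le|d|^2+2\epsilon_k .
\]
Hence $f(x):=v^\infty(x)+(d-\xi^0)\cdot x$ is Lipschitz on $\R^n$ with constant $|d|$. By \eqref{line}, $f(z+se)=f(z)+|d|s$ for all $s$. We now argue as in \cite{CE01}. For every $x\in\R^n$ and $s>0$,
\[
|d|\big(s-|x-z-se|\big)\le f(x)-f(z)\le|d|\big(|x-z+se|-s\big).
\]
As $s\to\infty$, both bounds tend to $d\cdot(x-z)$. Since $v^\infty(0)=0$, we conclude that $v^\infty(x)=\xi^0\cdot x$.

By \eqref{classb}, Corollary~\ref{cor:flat} applies. It shows that $\nabla v^k\to\xi^0$ uniformly in $B_{1/2}$. This contradicts the second inequality in \eqref{blowup}.
\end{proof}

\begin{proposition}[Uniform $C^{1,\alpha}$ estimate]\label{prop:Holder}
Let $u\in C^\infty(B_r(x_0))$ solve \eqref{smoothPDE} with $p=p_0(n,q)$. Suppose that $E\le\lambda$ in $B_r(x_0)$ for some $\lambda>0$, and put $M_i:=\psi_i^{-1}(\lambda)$. Then for all $x\in B_r(x_0)$ and all $i$,
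\[
|u_{x_i}(x)-u_{x_i}(x_0)|\le c\,M_i\bigg(\frac{\max_jM_j}{\min_jM_j}\,\frac{|x-x_0|}{r}\bigg)^\alpha ,
\]
where $c$ and $\alpha\in(0,1)$ depend only on $n$ and $q$.
\end{proposition}

\begin{proof}
{\bf Step 1 (shifted functions).}
Let $\xi:=\nabla u(x_0)$. For $s,m>0$ define
\[
A_i(s):=\frac{\psi_i'(s)}s,\qquad\Psi_i(m):=m^2A_i(|\xi_i|+m).
\]
Assumption~\ref{assump:growth} says that
\begin{equation}\label{Agrowth}
z^{q-2}\le\frac{A_i(zs)}{A_i(s)}\le z^{p-2}\quad\text{for }0<z\le1 .
\end{equation}
For $\mu\ge1$ we have $1\le(|\xi_i|+\mu m)/(|\xi_i|+m)\le\mu$. Since $p\le2\le q$, it follows that
\begin{equation}\label{Psigrowth}
\mu^p\Psi_i(m)\le\Psi_i(\mu m)\le\mu^q\Psi_i(m).
\end{equation}
In particular, $\Psi_i$ is an increasing bijection of $(0,\infty)$.

We claim that for every $m>0$ the function
\begin{equation}\label{shiftb}
b_i(t):=\frac{m}{\Psi_i(m)}\big(\psi_i'(\xi_i+mt)-\psi_i'(\xi_i)\big)
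\end{equation}
satisfies \eqref{classb}. Let $\tau^*:=-\xi_i/m$, and let $\tau_i$ be the point of $[-1,1]$ nearest to $\tau^*$. For $t\in[-1,1]$ put
\[
z:=\frac{|\xi_i+mt|}{|\xi_i|+m}=\frac{|t-\tau^*|}{1+|\tau^*|}.
\]
Then $\frac12|t-\tau_i|\le z\le1$. This is clear if $|\tau^*|\le1$. If $\tau^*>1$, then $z=1-\frac{1+t}{1+\tau^*}\ge\frac{1-t}2$, and the case $\tau^*<-1$ is symmetric. Now $b_i'(t)=\psi_i''(\xi_i+mt)/A_i(|\xi_i|+m)$. So \eqref{growth2} and \eqref{Agrowth} give
\[
(p-1)z^{q-2}\le b_i'(t)\le(q-1)z^{p-2}\quad\text{for }t\ne\tau_i .
\]
Since $\frac32\le p\le2$ and $2(q-1)\le2^q$, the claim follows.

{\bf Step 2 (iteration on ellipsoids).}
Since $|\xi_i|\le M_i$, \eqref{growth1} and \eqref{Agrowth} show that $\Psi_i(2M_i)$ is comparable to $\lambda$, with constants depending only on $q$. Set $\lambda_*:=\max_i\Psi_i(2M_i)$, and $m_{i,l}:=\Psi_i^{-1}(2^{-l}\lambda_*)$ for $l\ge0$. By \eqref{Psigrowth},
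\begin{equation}\label{mil}
2M_i\le m_{i,0}\le cM_i,\qquad\tfrac12m_{i,l}\le m_{i,l+1}\le2^{-1/q}m_{i,l}.
\end{equation}
With $\theta$ from Proposition~\ref{prop:decay}, define
\[
L_l:=(\theta/2)^l\,r\min_im_{i,0},\qquad T_l:=\diag(L_l/m_{1,l},\dots,L_l/m_{n,l}).
\]
Then $T_0B_1\subset B_r$, and \eqref{mil} gives
\begin{equation}\label{nested}
T_lB_{\theta/2}\subset T_{l+1}B_1\subset T_lB_\theta .
\end{equation}
We prove by induction that
\begin{equation}\label{induction}
|u_{x_i}-\xi_i|\le m_{i,l}\quad\text{in }x_0+T_lB_1,\quad i=1,\dots,n.
\end{equation}
For $l=0$ this follows from $|u_{x_i}|\le M_i$. Suppose that it holds for some $l$, and put
\[
v(y):=\frac{u(x_0+T_ly)-\xi\cdot T_ly}{L_l},\qquad\text{so that}\quad v_{y_i}=\frac{u_{x_i}-\xi_i}{m_{i,l}} .
\]
Let $b_i$ be given by \eqref{shiftb} with $m=m_{i,l}$. The number $\Psi_i(m_{i,l})=2^{-l}\lambda_*$ does not depend on $i$, so $v$ satisfies \eqref{bPDE} in $B_1$. Since $\nabla v(0)=0$, Proposition~\ref{prop:decay} gives $|v_{y_i}|\le\frac12$ in $B_\theta$. By \eqref{mil} and \eqref{nested}, this proves \eqref{induction} for $l+1$.

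Let $\rho:=r\min_im_{i,0}/\max_im_{i,0}$. By \eqref{nested}, $T_lB_1$ contains the ball of radius $(\theta/2)^l\rho$. Hence
\[
|u_{x_i}(x)-\xi_i|\le c\,2^{-l/q}M_i\quad\text{if }|x-x_0|<(\theta/2)^l\rho .
\]
Together with the bound $|u_{x_i}-\xi_i|\le2M_i$ in $B_r(x_0)$, this proves the proposition with $\alpha=\log2/(q\log(2/\theta))$.
\end{proof}

We now return to a local minimizer $u$ and to its approximations $u^\epsilon$ on $B=B_{3r/2}$ from Section~\ref{sect:reg}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:aniso}]
In the setting of Theorem~\ref{thm:main} and of Theorem~\ref{thm:aniso}, respectively, put
\[
\lambda_0:=\fint_{B_{2r}}\phi(|\nabla u|)\,dx\qquad\text{and}\qquad\lambda_0:=\max_i\phi_i\Big(\frac1r\osc_{B_{2r}}u\Big).
\]
We apply Proposition~\ref{prop:Lip} to $u^\epsilon$ on the balls $B_{r/2}(x_0)\subset B$ with $x_0\in B_r$. In the first case we combine \eqref{Lip-energy} with Proposition~\ref{prop:conv}. In the second case we combine \eqref{Lip-osc} with \eqref{maxpr} and \eqref{psiphi}. We find $c_1=c_1(n,p,q)\ge1$ such that, for every $\lambda>c_1\lambda_0$ and all sufficiently small $\epsilon$,
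\begin{equation}\label{unif}
\max_i\psi_{i,\epsilon}(u^\epsilon_{x_i})\le\lambda\quad\text{in }B_r .
\end{equation}
Since $\psi_{i,\epsilon}^{-1}(\lambda)\to\phi_i^{-1}(\lambda)$, Proposition~\ref{prop:conv} gives $|u_{x_i}|\le\phi_i^{-1}(\lambda)$ a.e.\ in $B_r$. We let $\lambda\downarrow c_1\lambda_0$. As $\phi^{-1}(c_1\lambda_0)\le c_1\phi^{-1}(\lambda_0)$, both Lipschitz estimates follow.

If $p\ge p_0$, then $\cN(p,q)\subset\cN(p_0,q)$, so we may take $p=p_0$. By \eqref{unif}, Proposition~\ref{prop:Holder} applies to $u^\epsilon$ on $B_{r/2}(x_0)$ for every $x_0\in B_{r/2}$. Hence $\nabla u^\epsilon$ is bounded in $C^{0,\alpha}(B_{r/2})$ uniformly in $\epsilon$. By the Arzel\`a--Ascoli theorem, $u\in C^{1,\alpha}(B_{r/2})$. When all $\phi_i$ coincide, so do all $M_i$, and in the limit we obtain
\[
|\nabla u(x)-\nabla u(y)|\le c\,\phi^{-1}(\lambda)\Big(\frac{|x-y|}r\Big)^\alpha\quad\text{for }x,y\in B_{r/2}.
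\]
For $|x-y|\ge r/2$ this follows directly from the Lipschitz bound. Letting $\lambda\downarrow c_1\lambda_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
By \eqref{unif} there is $K>0$ such that $|u^\epsilon_{x_i}|\le K$ in $B_r$ for small $\epsilon$. In particular, $u^\epsilon\to u$ uniformly in $B_r$. Put $b_{i,\epsilon}(t):=\psi_{i,\epsilon}'(Kt)$. By \eqref{growth1}, \eqref{growth2} and \eqref{psiphi}, these functions are bounded on $[-1,1]$, and their derivatives have positive lower bounds on compact subsets of $[-1,1]\setminus\{0\}$. Both bounds are uniform for small $\epsilon$.

Let $x_0\in B_r$. Suppose that for some $\rho_k\to0$ and some $\xi\in\R^n$,
\begin{equation}\label{flatpoint}
\frac{u(x_0+\rho_ky)-u(x_0)}{\rho_k}\to\xi\cdot y\quad\text{uniformly for }y\in B_1 .
\end{equation}
The $L^\infty$ norm is lower semicontinuous under $L^1$ convergence. So we can choose $\epsilon_k\to0$ such that $|u^{\epsilon_k}-u|\le\rho_k^2$ in $B_r$ and
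\[
\|\nabla u-\xi\|_{L^\infty(B_{\rho_k/2}(x_0))}\le\|\nabla u^{\epsilon_k}-\xi\|_{L^\infty(B_{\rho_k/2}(x_0))}+\frac1k .
\]
Apply Corollary~\ref{cor:flat} to $v^k(y):=(u^{\epsilon_k}(x_0+\rho_ky)-u(x_0))/(K\rho_k)$, with $b_i^k=b_{i,\epsilon_k}$. It shows that the right-hand side tends to zero. So $\nabla u$ is continuous at $x_0$. This proves the first assertion.

Now let $q\le2$, that is, $q=2$ with our normalization. Then $\psi_{i,\epsilon}'(t)/t$ is nonincreasing on $(0,\infty)$. By \eqref{growth2}, $b_{i,\epsilon}'$ has a positive lower bound on all of $[-1,1]$, uniformly for small $\epsilon$. After rescaling, Lemma~\ref{lem:cacc1} with $t=-1$ bounds $D^2u^\epsilon$ in $L^2_{\loc}(B_r)$; note that $\nabla v_{x_j}=0$ where $v_{x_j}=-1$. Thus $u\in W^{2,2}_{\loc}(\Omega)$. By the density theorem for integrable functions \cite[Section~2.4.3]{EG92},
\[
\lim_{\rho\to0}\rho^{2-n}\int_{B_\rho(x_0)}|D^2u|^2\,dx=0\quad\text{for }\mathcal H^{n-2}\text{-a.e.\ }x_0\in\Omega .
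\]
At such a point, the rescaled functions in \eqref{flatpoint} are uniformly Lipschitz and their Hessians tend to zero in $L^2(B_1)$. A subsequence therefore converges uniformly to a linear function, and $\nabla u$ is continuous at $x_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB18} P. Bousquet and L. Brasco, \emph{$C^1$ regularity of orthotropic $p$-harmonic functions in the plane}, Anal. PDE \textbf{11} (2018), 813--854.

\bibitem{BB20} P. Bousquet and L. Brasco, \emph{Lipschitz regularity for orthotropic functionals with nonstandard growth conditions}, Rev. Mat. Iberoam. \textbf{36} (2020); arXiv:1810.03837.

\bibitem{BBJ16} P. Bousquet, L. Brasco and V. Julin, \emph{Lipschitz regularity for local minimizers of some widely degenerate problems}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{16} (2016), 1235--1274.

\bibitem{BBL24} P. Bousquet, L. Brasco and C. Leone, \emph{Singular orthotropic functionals with nonstandard growth conditions}, Rev. Mat. Iberoam. \textbf{40} (2024); arXiv:2211.07308.

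\bibitem{BBLV18} P. Bousquet, L. Brasco, C. Leone and A. Verde, \emph{On the Lipschitz character of orthotropic $p$-harmonic functions}, Calc. Var. Partial Differential Equations \textbf{57} (2018), Art.~88.

\bibitem{CF14} M. Colombo and A. Figalli, \emph{Regularity results for very degenerate elliptic equations}, J. Math. Pures Appl. \textbf{101} (2014), 94--117.

\bibitem{CE01} M. G. Crandall and L. C. Evans, \emph{A remark on infinity harmonic functions}, Electron. J. Differ. Equ. Conf. \textbf{6} (2001), 123--129.

\bibitem{Dem16} F. Demengel, \emph{Lipschitz interior regularity for the viscosity and weak solutions of the pseudo $p$-Laplacian equation}, Adv. Differential Equations \textbf{21} (2016), 373--400.

\bibitem{DSS10} D. De Silva and O. Savin, \emph{Minimizers of convex functionals arising in random surfaces}, Duke Math. J. \textbf{151} (2010), 487--532.

\bibitem{DE08} L. Diening and F. Ettwein, \emph{Fractional estimates for non-differentiable elliptic systems with general growth}, Forum Math. \textbf{20} (2008), 523--556.

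\bibitem{EG92} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{FF97} I. Fonseca and N. Fusco, \emph{Regularity results for anisotropic image segmentation models}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{24} (1997), 463--499.

\bibitem{Gia87} M. Giaquinta, \emph{Growth conditions and regularity, a counterexample}, Manuscripta Math. \textbf{59} (1987), 245--248.

\bibitem{Giu03} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{GM23} U. Guarnotta and S. Mosconi, \emph{A general notion of uniform ellipticity and the regularity of the stress field for elliptic equations in divergence form}, Anal. PDE \textbf{16} (2023), 1955--1988.

\bibitem{Kat26} Y. Katgi, \emph{Sharp gradient regularity for planar orthotropic $p$-harmonic functions}, arXiv:2612.15237 (2026).

\bibitem{LOS26} M. Lee, J. Ok and B. Stroffolini, \emph{Lipschitz regularity for orthotropic functionals with general growth}, arXiv:2607.04773 (2026).

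\bibitem{Lie91} G. M. Lieberman, \emph{The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations}, Comm. Partial Differential Equations \textbf{16} (1991), 311--361.

\bibitem{Lie05} G. M. Lieberman, \emph{Gradient estimates for anisotropic elliptic equations}, Adv. Differential Equations \textbf{10} (2005), 767--812.

\bibitem{LR18} P. Lindqvist and D. Ricciotti, \emph{Regularity for an anisotropic equation in the plane}, Nonlinear Anal. \textbf{177} (2018), 628--636.

\bibitem{MX26} Q. Miao and X. Xiao, \emph{$C^{1,\alpha}$-regularity of the planar orthotropic $p$-Laplacian equation}, arXiv:2612.16748 (2026).

\bibitem{Moo20} C. Mooney, \emph{Minimizers of convex functionals with small degeneracy set}, Calc. Var. Partial Differential Equations \textbf{59} (2020), Art.~74.

\bibitem{UU} N. N. Ural'tseva and A. B. Urdaletova, \emph{The boundedness of the gradients of generalized solutions of degenerate quasilinear nonuniformly elliptic equations}, Vestnik Leningrad Univ. Math. \textbf{16} (1984), 263--270.

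\end{thebibliography}

\end{document}
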